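# Savin's flatness theorem for Allen–Cahn systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Savin proved that an entire minimizer of the scalar Allen–Cahn energy with an asymptotically flat interface is one-dimensional. We prove this for maps $u:\mathbb R^n\to\mathbb R^m$, for all $n$ and $m$, without symmetry or a comparison principle. We assume that the minimizing heteroclinic is unique, and that either it is nondegenerate or the potential is real analytic. For two wells this classifies all entire minimizers in dimensions $n\le7$. Without uniqueness of the heteroclinic, we prove that the blow-down is unique and that the excess obeys the sharp bound $CR^{n-2}$.

## 1. Introduction

### Setting

Let $n\ge2$ and $m\ge1$, and put
$$e(u)=\tfrac12|\nabla u|^2+W(u),\qquad J(u,\Omega)=\int_\Omega e(u).$$
A *minimizer* is a bounded map $u\in H^1_{loc}(\mathbb R^n;\mathbb R^m)$ that minimizes $J$ under bounded, compactly supported perturbations. It is a $C^2$ solution of $\Delta u=DW(u)$. We always assume the following two hypotheses.

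**(H1)** $W\in C^2(\mathbb R^m)$, $W\ge0$ and $\liminf_{|p|\to\infty}W(p)>0$. The set of wells $A=\{W=0\}$ is finite, and $D^2W$ is positive definite on $A$.

Let $d_W(p,q)$ be the infimum of $\int\sqrt{2W(\gamma)}\,|\gamma'|$ over paths from $p$ to $q$. Fix distinct wells $a_\pm$ and set $\sigma=d_W(a_-,a_+)$.

**(H2)** $\sigma<d_W(a_-,a)+d_W(a,a_+)$ for every other well $a$. (This is vacuous for two wells.)

A *connection* is a map $g:\mathbb R\to\mathbb R^m$ with $g(\pm\infty)=a_\pm$ and with the least possible energy, $\int\frac12|g'|^2+W(g)=\sigma$. Connections exist under (H1) and (H2) [MS]. We count them up to translation. A connection is *nondegenerate* if the $L^2$ kernel of $-\partial_t^2+D^2W(g)$ is spanned by $g'$. Some statements use a third hypothesis.

**(H3)** Every connection is nondegenerate, or $W$ is real analytic.

For a unit vector $\nu$, let $u_\nu=a_\pm$ on $\{\pm x\cdot\nu>0\}$. A minimizer is *asymptotically flat with normal $\nu$* if $u(R_k\,\cdot)\to u_\nu$ in $L^1(B_1)$ for some sequence $R_k\to\infty$. It is *planar* if $u(x)=g(x\cdot\nu)$ for a connection $g$ and a unit vector $\nu$.

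### Previous results

For $m=1$, Savin [S1], [S2, Theorem 1.1] proved that asymptotically flat minimizers are planar. Hence all nonconstant minimizers are planar for $n\le7$. This last statement fails for $n\ge8$ [LWW]. Wang [Wa] replaced minimality by unit energy density at infinity. Preprints from 2026 classify the stable solutions of $\Delta u=u^3-u$ for $n=3$ [C+, L+] and for $n\le7$ [OA]. All of these results are scalar.

For systems, the comparison principle and Modica's gradient inequality are unavailable in general; see [Be]. The best results I know are the following.

- Sandier and Sternberg [SS, Theorem 1.3] proved that asymptotically flat minimizers are planar when $n=m=2$, for triple-well potentials with unique connections. Fusco [Fu] had characterized layered minimizers for $n=2$ with nondegenerate connections.
- For $n\ge3$, rigidity was known under extra structure. Examples are a reflection symmetry of $W$ and $u$, which pins the interface [AF2], and monotonicity together with sign conditions on the coupling [FG].

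### New results

**Theorem 1.** *Let $n\ge2$ and $m\ge1$, and suppose the connection from $a_-$ to $a_+$ is unique. If $n\ge3$, assume also (H3). Then every asymptotically flat minimizer is planar.*

**Corollary 2.** *If in addition $A=\{a_-,a_+\}$ and $n\le7$, then every nonconstant minimizer is planar.*

For scalar double wells the hypotheses hold automatically, so Theorem 1 contains Savin's theorem (see Section 6). It also contains the theorem of Sandier and Sternberg. To my knowledge it is new for all $n\ge3$, $m\ge2$.

For the case of several connections, put $\phi=d_W(a_-,\cdot)$ and define the *excess*
$$\mathcal E(\Omega,\nu)=\int_\Omega \big(e(u)-\partial_\nu[\phi(u)]\big).$$
Every locally Lipschitz $v$ satisfies $|\partial_\nu[\phi(v)]|\le\sqrt{2W(v)}\,|\partial_\nu v|$ a.e. Hence
$$e(v)-\partial_\nu[\phi(v)]\ \ge\ \tfrac12\big(|\nabla v|^2-|\partial_\nu v|^2\big)\ \ge\ 0. \tag{1.1}$$

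**Theorem 3.** *Let $u$ be an asymptotically flat minimizer with normal $\nu$.*

*(a) Under (H1) and (H2) alone, $u(R\,\cdot)\to u_\nu$ in $L^1_{loc}$ as $R\to\infty$, and $\mathcal E(B_R,\nu)\le CR^{n-2}$ for all large $R$.*

*(b) If there are finitely many connections and (H3) holds, then either $u$ is planar or $\liminf_{R\to\infty}R^{2-n}\mathcal E(B_R,\nu)>0$.*

With exactly two nondegenerate connections there are nonplanar, asymptotically flat minimizers on $\mathbb R^2$, the double heteroclinics [Sc, Fu]; see also [ABG]. Extended trivially to $\mathbb R^n$, they show that uniqueness cannot be dropped from Theorem 1 and that the exponent $n-2$ is sharp. I do not know whether (H3) can be dropped.

### Method

We follow De Giorgi's scheme of excess decay by harmonic approximation. Excess methods were used for diffuse interfaces in [Wa] and for the abelian Higgs model in [DHP]. The function $\phi$ comes from the $\Gamma$-convergence theory [Mo, Ba]. As in [ABG, Sc], we regard $u$ as a map from $\mathbb R^{n-1}$ into a space of profiles.

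The proof has two main points.

1. A competitor built in two layers, of widths $1$ and $\delta R$, shows that the normalized excess decays while it exceeds $\kappa R^{-2}$, for *every* $\kappa>0$. Here $\kappa$ plays the role of Savin's parameter $\theta_0$. Degenerate connections are handled by an analytic Lyapunov–Schmidt reduction, as in [Si], and a theorem of Valette.
2. A monotonicity formula in the horizontal variables, like the one for harmonic maps, shows that a normalized excess of size $o(R^{-2})$ must vanish.

## 2. Preliminaries

Put $d=n-1$. Balls in $\mathbb R^n$ are denoted $B_r$, and balls in $\mathbb R^d$ are denoted $D_r$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mathbb R)$. Constants $C,c>0$ depend on $n$, $W$ and $\sup|u|$.

All maps into $\mathbb R^m$ that we estimate take values in a fixed ball. There $W$ is comparable to $\operatorname{dist}(\cdot,A)^2$, and
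$$W(sp+(1-s)q)\le sW(p)+(1-s)W(q)+C|p-q|^2\qquad(0\le s\le1), \tag{2.1}$$
$$|\phi(p)-\phi(q)|\le C|p-q|\big(\sqrt{W(p)}+|p-q|\big). \tag{2.2}$$
Fix $\delta_0>0$ such that the closed $\delta_0$-balls about the wells are disjoint and $D^2W\ge c$ on them.

The following facts are standard. Part (d) also follows from the density estimate in [AF1].

**Lemma 4.** *Let $u$ be a minimizer and $a\in A$.*

*(a) $|\nabla u|\le C$ and $J(u,B_r(x))\le Cr^d$.*

*(b) For Lipschitz $v$ and $L\ge1$,*
$$J(u,B_r)\le J(v,B_{r+L})+\frac CL\int_{B_{r+L}\setminus B_r}\big(e(u)+e(v)+|u-v|^2\big).$$

*(c) If $|u-a|\le\delta_0$ in $B_r(x)$, then $|u(x)-a|+|\nabla u(x)|\le Ce^{-cr}$.*

*(d) If $r_k\to\infty$ and $r_k^{-n}\int_{B_{r_k}(x_k)}|u-a|^2\to0$, then $u(x_k)\to a$.*

*Proof.* (a) Use interior estimates, and compare $u$ with a map equal to $a$ in $B_{r-1}(x)$.

(b) Interpolate linearly from $v$ to $u$ across each of $\lfloor L\rfloor$ disjoint annuli of width one. Apply minimality and (2.1), and average.

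(c) We have $\Delta|u-a|^2\ge c|u-a|^2$ in $B_r(x)$. Use an exponential barrier and then interior estimates.

(d) For any fixed centre put $q(r)=r^{-n}\int_{B_r}|u-a|^2$, with $r\ge4$. Since $|\Delta u|\le C|u-a|$, Caccioppoli's inequality gives $J(u,B_{3r/4})\le Cr^nq(r)$. Then (b) with $v=a$ gives $J(u,B_{r/2})\le Cr^dq(r)$.

Let $\beta$ be a Lipschitz function equal to $0$ on the $\delta_0$-ball about $a$ and to $1$ on the $\delta_0$-balls about the other wells. Then $|\nabla[\beta(u)]|\le Ce(u)$. If $q(r)$ is small, $\beta(u)$ vanishes on half of $B_{r/2}$. The Sobolev–Poincaré inequality then gives
$$|B_{r/2}\cap\{\beta(u)=1\}|\le Cr^nq(r)^{n/d}.$$
Off this set $|u-a|^2\le CW(u)$. Therefore
$$q(r/2)\le C\big(q(r)/r+q(r)^{n/d}\big).$$
So there are $r_0,q_0>0$ such that $q(r/2)\le q(r)$ whenever $r\ge r_0$ and $q(r)\le q_0$. Iterate from $r_k$ down to a radius in $[r_0/2,r_0)$, and use the gradient bound. ∎

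## 3. The space of profiles

Let $X$ be the affine space of $U\in H^1_{loc}(\mathbb R;\mathbb R^m)$ with $U-a_\pm\in H^1(\mathbb R_\pm)$. Define
$$V(U)=\int_{\mathbb R}\big(\tfrac12|U'|^2+W(U)\big)-\sigma\ \ge0,\qquad b(U)=\int_{\mathbb R}\big(\mathbf 1_{t>0}-\sigma^{-1}\phi(U)\big)\,dt .$$
The set $\{V\le1\}$ is bounded in $L^\infty$, because $\phi(U)\le\sigma+V(U)$ and $\phi(p)\to\infty$ as $|p|\to\infty$.

By (2.2), the *centre* $b(U)$ is well defined. It satisfies $b(U(\cdot-h))=b(U)+h$, and
$$|b(U)-b(\tilde U)|\le C\|U-\tilde U\|\qquad\text{if }V(U),\ V(\tilde U),\ \|U-\tilde U\|\le1. \tag{3.1}$$
A connection $g$ is *centred* if $b(g)=0$. Every connection satisfies $\frac12|g'|^2=W(g)$, so $\|g'\|^2=\sigma$. It converges exponentially to $a_\pm$, and $g',g''$ decay exponentially. Also $\|g(\cdot-h)-g\|^2\le C|h|$.

**Lemma 5.** *If $V(U_k)\to0$, then a subsequence of $U_k(\cdot+b(U_k))$ converges in $H^1$ to a centred connection.*

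*Proof.* By (3.1), it suffices to find some translates that converge. Translate so that $\phi(U_k(0))=\sigma/2$. A subsequence converges locally uniformly, and weakly in $H^1_{loc}$, to a map $g$ of energy at most $\sigma$. This map has limits $p_\pm\in A$ at $\pm\infty$, and
$$d_W(a_-,p_-)+d_W(p_-,g(0))+d_W(g(0),p_+)+d_W(p_+,a_+)\le\sigma .$$
By (H2), $p_\pm\in\{a_-,a_+\}$. Since $\phi(g(0))=\sigma/2$, the same inequality forces $p_\pm=a_\pm$. Thus $g$ is a connection and no energy is lost in the limit.

It follows that $U_k'\to g'$ in $L^2$, and that the energy of $U_k$ on $\{|t|>T\}$ is small for large $T$ and $k$. On these tails $U_k$ must then stay within $\delta_0$ of $a_\pm$, so $|U_k-a_\pm|^2\le CW(U_k)$ there. This gives convergence in $L^2$. ∎

Consequently there is $\delta_1>0$ such that, for a fixed centred connection $g$,
$$\|U-g(\cdot-b(U))\|\le C\qquad\text{whenever }V(U)\le\delta_1. \tag{3.2}$$
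If the connection is unique, the left side tends to $0$ as $V(U)\to0$.

We will use the following part of Valette's Lipschitz conic structure theorem [V], which is restated in [VV, Section 2].

**Theorem (Valette).** *Let $\Sigma\subset\mathbb R^q$ be subanalytic with $0\in\Sigma$. For small $r>0$ there is a Lipschitz, norm-preserving homeomorphism $\Theta$ from the cone with vertex $0$ over $\Sigma\cap\{|x|=r\}$ onto $\Sigma\cap\{|x|\le r\}$, such that $\pi_s(x)=\Theta(s\Theta^{-1}(x))$ is $Cs$-Lipschitz for each $s\in[0,1]$.*

**Lemma 6.** *Assume (H3), and suppose there are finitely many centred connections $g_1,\dots,g_N$. For small $\delta_1$, the set $\{V\le\delta_1\}$ is the union of sets $X_1,\dots,X_N$ at positive mutual $L^2$ distance. For each $j$ there are*

- *a closed ball $\mathbb B\subset\mathbb R^\ell$ centred at $0$, with $\ell\ge0$,*
- *profiles $G_\lambda\in X$ for $\lambda\in\mathbb B$, with $G_0=g_j$,*
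- *maps $\Lambda:X\to\mathbb B$ and $\rho_s:\mathbb B\to\mathbb B$ for $0\le s\le1$,*

*such that the following hold with $F(\lambda)=V(G_\lambda)$.*

*(a) For $\pm t\ge0$,*
$$|G_\lambda(t)-a_\pm|+|G_\lambda'(t)|\le Ce^{-c|t|},\qquad |G_\lambda(t)-G_{\lambda'}(t)|\le Ce^{-c|t|}|\lambda-\lambda'|.$$

*(b) $\rho_0=0$, $\rho_1=\mathrm{id}$, $F\circ\rho_s\le CF$, and*
$$|\rho_s(\lambda)-\rho_{s'}(\lambda')|\le C\big(|\lambda-\lambda'|+|\lambda||s-s'|\big).$$

*(c) $\Lambda$ is Lipschitz for the $L^2$ distance, $\Lambda(U)\to0$ as $V(U)\to0$, and $F(\Lambda(U))\le CV(U)$ on $X$. Moreover*
$$\|U-G_{\Lambda(U)}(\cdot-b(U))\|^2\le CV(U)\qquad\text{for }U\in X_j.$$

*Proof.* Write $g=g_j$.

*Reduction.* The functional $V$ is $C^2$ on $X=g+H^1$. Its Hessian at $g$ is nonnegative and is a compact perturbation of a coercive form. So its kernel has a finite basis $\psi_0=g',\psi_1,\dots,\psi_\ell$. Choose $\eta_0,\dots,\eta_\ell\in C_c^\infty(\mathbb R;\mathbb R^m)$ with $\langle\eta_i,\psi_{i'}\rangle=\delta_{ii'}$. The Hessian is coercive on the complement
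$$Y=\{z\in H^1:\langle z,\eta_i\rangle=0\text{ for all }i\}.$$
The implicit function theorem gives, for small $\lambda\in\mathbb R^\ell$, a $C^1$ family
$$\Gamma_\lambda\in g+\sum_{i\ge1}\lambda_i\psi_i+Y,\qquad \Gamma_0=g,\qquad DV(\Gamma_\lambda)|_Y=0.$$
Set $F(\lambda)=V(\Gamma_\lambda)$. By Taylor's formula,
$$V(\Gamma_\lambda+z)\ge F(\lambda)+c\|z\|_{H^1}^2\qquad\text{for small }\lambda\text{ and small }z\in Y. \tag{3.3}$$

*Proof of (a).* The function $\Gamma_\lambda''-DW(\Gamma_\lambda)$ is a linear combination of the $\eta_i$ with bounded coefficients. Take $T$ large and $\lambda$ small. On $\{\pm t\ge T\}$ we then have $\Gamma_\lambda''=DW(\Gamma_\lambda)$ and $|\Gamma_\lambda-a_\pm|\le\delta_0$. Both $\xi=\Gamma_\lambda-a_\pm$ and $\xi=\Gamma_\lambda-\Gamma_{\lambda'}$ satisfy $(|\xi|^2)''\ge c|\xi|^2$ there. Hence
$$|\xi(t)|\le|\xi(\pm T)|\,e^{-c(|t|-T)}.$$
Together with $H^1\subset L^\infty$ and the equation, this proves the bounds in (a) for $\Gamma_\lambda$. By (3.1), they also hold for
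$$G_\lambda=\Gamma_\lambda(\cdot+b(\Gamma_\lambda)).$$

*Proof of (b).* This is trivial if $\ell=0$. Otherwise $W$ is analytic, and it extends holomorphically to a complex neighbourhood of $\overline{g(\mathbb R)}$. Therefore
$$V(g+v)=\int\tfrac12\, v'\cdot v'+W(g+v)-W(g)-DW(g)\cdot v$$
is analytic near $v=0$ in $H^1$. By the analytic implicit function theorem, $F$ is analytic.

If $\lambda$ is small and $F(\lambda)=0$, then $\Gamma_\lambda$ is a connection close to $g$, hence a small translate of $g$. The condition $\langle\Gamma_\lambda-g,\eta_0\rangle=0$ forces $\Gamma_\lambda=g$, so $\lambda=0$.

Apply Valette's theorem to the union $\Sigma\subset\mathbb R^{\ell+1}$ of the graphs of $0$ and of $F$ over a small closed ball. These graphs meet only at the origin, and $|\pi_s(x)|=s|x|$. By continuity in $s$, each $\pi_s$ preserves each graph. For $\lambda$ in a small ball $\mathbb B$, write
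$$\pi_s(\lambda,0)=(\rho_s(\lambda),0),\qquad \pi_s(\lambda,F(\lambda))=(\lambda^*,F(\lambda^*)).$$
The Lipschitz bound for $\pi_s$ gives $|\rho_s(\lambda)-\lambda^*|+F(\lambda^*)\le CF(\lambda)$. Since $F$ is Lipschitz, $F(\rho_s(\lambda))\le CF(\lambda)$. The other claims follow from the Lipschitz bounds for $\pi_s$ and $\Theta$.

*Proof of (c).* Put $\tau_j(U)=\min_h\|U(\cdot+h)-g_j\|_{H^1}$. For a small $\tau>0$, set
$$X_j=\{V\le\delta_1\}\cap\{\tau_j\le\tau\}.$$
The translation orbits of the $g_j$ are at positive mutual $L^2$ distance, so the same holds for the $X_j$. By Lemma 5, the $X_j$ cover $\{V\le\delta_1\}$ once $\delta_1$ is small in terms of $\tau$.

Let $U\in X_j$, and let $h_0$ attain $\tau_j(U)$. Consider $p_U(h)=\langle U(\cdot+h)-g,\eta_0\rangle$. We have $|p_U(h_0)|\le C\tau_j(U)$. Also $p_U'\ge\frac12$ on $[h_0-c_1,h_0+c_1]$, with $c_1$ independent of the small number $\tau$. So $p_U$ has a zero $h(U)$ within $C\tau_j(U)$ of $h_0$. Define
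$$\Lambda_i(U)=\langle U(\cdot+h(U))-g,\eta_i\rangle,\qquad 1\le i\le\ell.$$
Then $z=U(\cdot+h(U))-\Gamma_{\Lambda(U)}$ lies in $Y$, and $|\Lambda(U)|+\|z\|_{H^1}\le C\tau_j(U)$. By (3.3) and (3.1),
$$F(\Lambda(U))+c\|z\|^2\le V(U),\qquad |b(U)-h(U)-b(\Gamma_{\Lambda(U)})|\le C\|z\|.$$
These give both inequalities in (c) on $X_j$.

To see that $\Lambda$ is Lipschitz on $X_j$, it suffices to consider $U,\tilde U\in X_j$ with $\|U-\tilde U\|\le\tau$, because $\Lambda$ is bounded. Then $\|g(\cdot-h(U))-g(\cdot-h(\tilde U))\|\le C\tau$. For small $\tau$ this implies $|h(\tilde U)-h_0|\le c_1$. Therefore
$$\tfrac12|h(U)-h(\tilde U)|\le|p_U(h(\tilde U))-p_{\tilde U}(h(\tilde U))|\le C\|U-\tilde U\|,$$
and the Lipschitz bound for $\Lambda$ follows.

Finally, set $\Lambda=0$ on the other sets $X_i$. Extend $\Lambda$ to a Lipschitz map on $X$, and project it onto $\mathbb B$. On $\{V>\delta_1\}$, the bound $F\circ\Lambda\le CV$ holds because $F$ is bounded. Lemma 5 gives $\Lambda(U)\to0$ as $V(U)\to0$. ∎

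## 4. Decay of the excess

In this section $u$ is a minimizer with $|u(0)-a_\pm|>\delta_0$. For $R,E>0$, call the triple $(R,\nu,E)$ *flat* if
$$|u-a_\pm|\le\delta_0\ \text{ on }B_{4R}\cap\{\pm x\cdot\nu\ge R/4\},\qquad \mathcal E(B_{4R},\nu)\le ER^d .$$

**Proposition 7.** *There is $\theta=\theta(n)\in(0,\frac1{32}]$ with the following property. Let $(R_k,\nu_k,E_k)$ be flat triples with $E_k\to0$, and assume one of the following.*

- ***(A)** $R_kE_k\to\infty$.*
- ***(B)** The connection is unique, and $\inf R_kE_k>0$.*
- ***(C)** There are finitely many connections, (H3) holds, $R_kE_k\to0$, and $\inf R_k^2E_k>0$.*

*Then, along a subsequence, there are unit vectors $\nu_k'$ with $|\nu_k'-\nu_k|\le C\sqrt{E_k}$ such that $(\theta R_k,\nu_k',E_k/4)$ is flat. Moreover $u(R_k\,\cdot)-u_{\nu_k}\to0$ in $L^1(B_{1/2})$ along this subsequence.*

*Proof.* We drop the index $k$ and pass to subsequences freely. Use coordinates $x=(y,t)\in\mathbb R^d\times\mathbb R$ in which $\nu=e_n$. In all three cases $R^2E$ is bounded below. Hence $R\to\infty$, and errors $O(e^{-cR})$ are $o(ER^d)$.

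**Step 1: slices.** By Lemma 4(c),
$$|u-a_\pm|+|\nabla u|\le Ce^{-cR}\qquad\text{for }|y|\le R,\ \ R/2\le\pm t\le R. \tag{4.1}$$
Choose $\chi\in C_c^\infty((-R,R);[0,1])$ with $\chi=1$ on $[-R/2,R/2]$ and $|\chi'|\le1$. Set
$$U(y,t)=a_\pm+\chi(t)\big(u(y,t)-a_\pm\big)\qquad\text{for }\pm t\ge0.$$
Then $U(y):=U(y,\cdot)\in X$. For any map $Z(y,t)$ with slices in $X$, put
$$\varepsilon_Z(y)=\tfrac12\|\nabla_yZ(y)\|^2+V(Z(y))=\int_{\mathbb R}e(Z)\,dt-\sigma .$$
Write $\varepsilon=\varepsilon_U$. By (4.1),
$$\int_{D_R}\varepsilon\le(1+o(1))ER^d .$$

The function $b(y)=b(U(y))$ is Lipschitz, and for a.e. $y$,
$$\int_{\mathbb R}\nabla[\phi(U)]\,dt=\sigma(-\nabla b,1). \tag{4.2}$$
Since $|\nabla[\phi(U)]|\le e(U)$, we get $\sigma\sqrt{1+|\nabla b|^2}\le\sigma+\varepsilon$. Thus
$$|\nabla b|\le\sqrt{2\varepsilon/\sigma}+\varepsilon/\sigma. \tag{4.3}$$

**Step 2: the interface has height $o(R)$.** Fix a centred connection $g$. On all of $D_R$ we have the crude bound $|b|+\|U-g(\cdot-b)\|^2\le CR$. The set $\{V(U)>\delta_1\}$ has measure at most $CER^d$. So (3.2) gives
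$$\int_{D_R}\|U-g(\cdot-b)\|^2=o(R^n).$$
Let $\bar b$ be the mean of $b$ on $D_R$. By (4.3) and Poincaré's inequality, $\int_{D_R}|b-\bar b|=o(R^n)$. We may assume that $\bar b/R\to t_0$. Then
$$u(R\,\cdot)\to u_{e_n}(\cdot-t_0e_n)\qquad\text{in }L^2\big(D_1\times(-\tfrac12,\tfrac12)\big).$$
By Lemma 4(d), the convergence is locally uniform off $\{t=t_0\}$. The assumption on $u(0)$ forces $t_0=0$. This proves the last assertion of the proposition.

Combining this with flatness, we find $H$ with $1\le H=o(R)$ such that $|u-a_\pm|\le\delta_0$ for $|y|\le3R/4$ and $H\le\pm t\le2R$. Lemma 4(c) gives $|U-a_\pm|\le Ce^{-c(|t|-H)}$ for $|y|\le R/2$ and $\pm t\ge H$. Hence
$$\|U(y)-g\|^2+|b(y)|\le CH\qquad\text{on }D_{R/2}. \tag{4.4}$$

**Step 3: Lipschitz approximation.** Let $\mathcal M$ be the Hardy–Littlewood maximal operator, applied to functions extended by zero outside $D_R$. Set $K=D_{R/2}\cap\{\mathcal M\varepsilon\le1\}$. The weak type inequality gives $|D_{R/2}\setminus K|\le CER^d$.

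By (4.3) and the standard inequality
$$|b(y)-b(y')|\le C|y-y'|\big(\mathcal M|\nabla b|(y)+\mathcal M|\nabla b|(y')\big),$$
the restriction $b|_K$ is $C$-Lipschitz. Extend it to a $C$-Lipschitz function $h$ with $|h|\le CH$. Almost everywhere on $K$ we have $\nabla h=\nabla b$ and $\varepsilon\le1$. So (4.3) yields
$$\int_{D_{R/2}}|\nabla h|^2+\int_{D_{R/2}}|\nabla h-\nabla b|\le CER^d .$$

Let $\bar h$ be the mean of $h$ on $D_{R/2}$. The functions $(h(R\,\cdot)-\bar h)/(R\sqrt E)$ converge to some $f$, weakly in $H^1(D_{1/2})$ and strongly in $L^2$. Also
$$E^{-1/2}(\nabla b)(R\,\cdot)\rightharpoonup\nabla f\qquad\text{weakly in }L^1(D_{1/2}). \tag{4.5}$$

For measurable $S\subset D_{1/2}$, put $m_k(S)=(ER^d)^{-1}\int_{RS}\varepsilon$. Test (4.5) against bounded vector fields supported in $S$, and use (4.3) and Cauchy–Schwarz. The term $\varepsilon/\sigma$ contributes only $O(\sqrt E)$. We obtain
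$$\frac\sigma2\int_S|\nabla f|^2\le\liminf m_k(S)\le1. \tag{4.6}$$

**Step 4: approximation by model profiles.** We claim there are $G_\lambda$ and $\rho_s$ satisfying (a) and (b) of Lemma 6, with $G_0=g$ a centred connection, and a Lipschitz map $\lambda:D_{R/2}\to\mathbb B$, such that
$$|\nabla\lambda|^2+F(\lambda)\le C\varepsilon,\qquad \int_{D_{R/2}}|\lambda|^2=o(ER^{d+2}), \tag{4.7}$$
$$\int_{D_{R/2}}\|U-G_\lambda(\cdot-h)\|^2=o(ER^{d+1}). \tag{4.8}$$

Let $K'=K\cap\{V(U)\le\delta_1\}$. Its complement in $D_{R/2}$ has measure at most $CER^d$. By (4.4), the integrand in (4.8) is at most $CH=o(R)$, whatever the choice of $\lambda$. So we need only prove (4.8) on $K'$, where $h=b$.

In cases (A) and (B), take $\mathbb B=\{0\}$ and $\lambda\equiv0$. In case (A), (3.2) bounds the integral over $K'$ by $CR^d=o(ER^{d+1})$. In case (B) the integral is $o(R^d)$, by the sentence after (3.2) and the fact that the mean of $V(U)$ tends to zero. This is again $o(ER^{d+1})$.

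In case (C), choose $j$ such that $U(y)\in X_j$ on at least a fraction $1/(2N)$ of $D_{R/2}$. Take $g=g_j$, the objects given by Lemma 6, and $\lambda(y)=\Lambda(U(y))$. Lemma 6(c) gives the first bound in (4.7). It also gives $\int|\lambda|^2=o(R^d)$, which is $o(ER^{d+2})$ because $R^2E$ is bounded below.

Let $M$ be the set of $y\in D_{R/2}$ with $U(y)\in X_i$ for some $i\ne j$. The integrand in (4.8) is at most $C\varepsilon$ on $K'\setminus M$. By (3.2), it is at most $C$ on $K'\cap M$. It remains to estimate $|M|$.

For a small fixed $c_0>0$, the Lipschitz function
$$\beta(y)=\min\{1,\ c_0^{-1}\operatorname{dist}_{L^2}(U(y),X_j)\}$$
equals $1$ on $M$ and vanishes where $U(y)\in X_j$. Thus $\nabla\beta=0$ a.e. on $\{V(U)\le\delta_1\}$. Elsewhere $|\nabla\beta|\le C\sqrt\varepsilon\le C\varepsilon$. Since $\beta$ vanishes on a fixed fraction of $D_{R/2}$, the Sobolev–Poincaré inequality gives
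$$|M|\le|M|^{1/d}\|\beta\|_{L^{d/(d-1)}(D_{R/2})}\le C|M|^{1/d}ER^d,$$
with the $L^\infty$ norm if $d=1$. Using $|M|^{1/d}\le CR$ and $RE\to0$, we first get $|M|=o(R^d)$. Substituting this back gives $|M|=o(ER^{d+1})$. The claim is proved.

**Step 5: the competitor.** The measures $E^{-1}(\varepsilon+|\nabla h|^2)(Rz)\,dz$ on $D_{1/2}$ converge weakly to a finite measure $\mu$. Choose $r\in(\frac14,\frac12)$ with $\mu(\partial D_r)=0$. Let $f^*\in H^1(D_{1/2})$ be harmonic in $D_r$ and equal to $f$ outside $D_r$. We claim that
$$\limsup m_k(D_r)\le\frac\sigma2\int_{D_r}|\nabla f^*|^2. \tag{4.9}$$

Fix $\hat f\in C^\infty(\overline{D_{1/2}})$ and $\delta>0$ with $r+2\delta<\frac12$. Put $Q=\overline{D_{r+2\delta}}\setminus D_r$. Let $s(y)\in[0,1]$ equal $0$ on $D_{rR}$ and $1$ outside $D_{(r+\delta)R}$, with $|\nabla s|\le1/(\delta R)$. Define
$$\hat h=\bar h+R\sqrt E\,\hat f(\cdot/R),\qquad \tilde h=sh+(1-s)\hat h,\qquad\tilde\lambda=\rho_s(\lambda),$$
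$$P(y,t)=G_{\tilde\lambda(y)}\big(t-\tilde h(y)\big).$$
On $D_{rR}$ we have $P=g(t-\hat h)$, so $\varepsilon_P=\frac\sigma2|\nabla\hat h|^2$. On $RQ$, parts (a) and (b) of Lemma 6 and (4.7) give
$$\begin{aligned}\varepsilon_P&\le C\big(|\nabla\tilde h|^2+|\nabla\tilde\lambda|^2+F(\tilde\lambda)\big)\\&\le C\Big(\varepsilon+|\nabla h|^2+|\nabla\hat h|^2+\frac{|h-\hat h|^2+|\lambda|^2}{\delta^2R^2}\Big).\end{aligned} \tag{4.10}$$

Outside $D_{(r+\delta)R}$ we have $P=G_\lambda(\cdot-h)$. The region $D_{(r+2\delta)R}\setminus D_{(r+\delta)R}$ contains $\lfloor\delta R\rfloor$ disjoint annuli of width one. By (4.8), one of them satisfies
$$\int_{D_{r_1+1}\setminus D_{r_1}}\|U-P\|^2=o(ER^d). \tag{4.11}$$
Let $\zeta(y)\in[0,1]$ be $1$-Lipschitz, equal to $1$ on $D_{r_1}$ and to $0$ outside $D_{r_1+1}$. Set $Z=\zeta P+(1-\zeta)U$. By (2.1) and the convexity of the Dirichlet term,
$$V(Z)\le\zeta V(P)+(1-\zeta)V(U)+C\|U-P\|^2.$$
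So on the chosen annulus,
$$\varepsilon_Z\le C\big(\varepsilon_P+\varepsilon+\|U-P\|^2\big). \tag{4.12}$$

Now compare $u$ with $v=u+\chi(Z-U)$ in $D_{r_1+1}\times(-R,R)$. The two maps agree on the boundary. For $|t|\le R/2$ we have $u=U$ and $v=Z$. For $R/2\le|t|\le R$ both energies are $O(e^{-cR})$. This follows from (4.1) and Lemma 6(a), because $|\tilde h|=o(R)$ and $|\nabla\tilde h|+|\nabla\tilde\lambda|\le CR$. Minimality therefore gives
$$\int_{D_{r_1+1}}\varepsilon\le\int_{D_{r_1+1}}\varepsilon_Z+O(e^{-cR}).$$
Divide by $ER^d$, and use (4.7) and (4.10)–(4.12):
$$\limsup m_k(D_r)\le\frac\sigma2\int_{D_r}|\nabla\hat f|^2+C\mu(Q)+C\int_Q\Big(|\nabla\hat f|^2+\frac{|f-\hat f|^2}{\delta^2}\Big).$$
Here $C$ is independent of $\hat f$ and $\delta$. Let $\hat f\to f^*$ in $H^1$, noting that $f^*=f$ on $Q$. Then let $\delta\to0$. This proves (4.9).

By (4.6) and (4.9), $\int_{D_r}|\nabla f|^2\le\int_{D_r}|\nabla f^*|^2$. Hence $f=f^*$ is harmonic in $D_r$. Applying (4.6) to $D_r\setminus D_{4\theta}$ and subtracting from (4.9), we get
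$$\limsup m_k(D_{4\theta})\le\frac\sigma2\int_{D_{4\theta}}|\nabla f|^2. \tag{4.13}$$

**Step 6: tilting.** Put $p=\nabla f(0)$ and
$$\nu'=\frac{(-\sqrt E\,p,\,1)}{\sqrt{1+E|p|^2}}.$$
By (4.6) and harmonicity, $|p|\le C$. Thus $|\nu'-\nu|\le C\sqrt E$.

On $B_{4\theta R}$ we have $u=U$. By (1.1), applied to $U$, and by (4.2),
$$\mathcal E(B_{4\theta R},\nu')\le\int_{D_{4\theta R}}\Big(\varepsilon+\sigma-\sigma\,\frac{1+\sqrt E\,p\cdot\nabla b}{\sqrt{1+E|p|^2}}\Big).$$
Using (4.5) and (4.13), and then (4.6) with interior estimates for harmonic functions, we obtain
$$\limsup\frac{\mathcal E(B_{4\theta R},\nu')}{ER^d}\le\frac\sigma2\int_{D_{4\theta}}|\nabla f-p|^2\le C(n)\,\theta^{d+2}.$$
Choose $\theta$ with $C(n)\theta^2<\frac14$. Then $\mathcal E(B_{4\theta R},\nu')\le\frac E4(\theta R)^d$ for large $k$.

Finally, if $x\in B_{4\theta R}$ and $\pm x\cdot\nu'\ge\theta R/4$, then $\pm t\ge\theta R/4-o(R)\ge H$. By Step 2, $|u(x)-a_\pm|\le\delta_0$. So $(\theta R,\nu',E/4)$ is flat. ∎

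We call a flat triple $(\theta R,\nu',E/4)$ with $|\nu'-\nu|\le C\sqrt E$ a *successor* of $(R,\nu,E)$. Here $C$ is the constant in Proposition 7.

## 5. Proofs of the main results

Let $u$ be asymptotically flat with normal $\nu$, along radii $L_k\to\infty$. This property is invariant under translation. By continuity of $u$, we may therefore assume $|u(0)-a_\pm|>\delta_0$. The conclusions of Theorems 1 and 3 are unaffected by the translation.

By Lemma 4(d), $u(L_k\,\cdot)\to u_\nu$ locally uniformly in $B_1\setminus\nu^\perp$. The divergence theorem then gives
$$\int_{B_{L_k/2}}\partial_\nu[\phi(u)]=\big(\sigma|D_{1/2}|+o(1)\big)L_k^d .$$
For every small $\delta>0$, Lemma 4(b) with $v=g(x\cdot\nu)$ and $L=\delta L_k$ gives
$$J(u,B_{L_k/2})\le\big(\sigma|D_{1/2+\delta}|+o(1)\big)L_k^d .$$
So, with $R_k=L_k/8$,
$$\text{there are flat triples }(R_k,\nu,E_k)\text{ with }R_k\to\infty\text{ and }E_k\to0. \tag{5.1}$$

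Put $\alpha=\min\{d,2\}$.

**Lemma 8.** *If there are flat triples $(R_i,\nu_i,E_i)$ with $R_i\to\infty$ and $R_i^\alpha E_i\to0$, then $u$ is planar.*

*Proof.* We first show that $\mathcal E(B_r,\nu_i)\to0$ for each fixed $r\ge1$. For $d\le2$ this is immediate, since $E_iR_i^d\to0$.

Let $d\ge3$. Drop the index $i$ and use coordinates with $\nu_i=e_n$. Put
$$\Phi(r)=\mathcal E\big(D_r\times(-R,R),e_n\big),\qquad 1\le r\le R.$$
The equation for $u$ gives
$$\operatorname{div}\Big(e(u)\,(y,0)-\sum_{l=1}^m(y\cdot\nabla_yu^l)\nabla u^l\Big)=d\,e(u)-|\nabla_yu|^2 .$$
Integrate over $D_r\times(-R,R)$, using (4.1) on the top and bottom:
$$\int_{D_r\times(-R,R)}\big(d\,e(u)-|\nabla_yu|^2\big)\le r\int_{\partial D_r\times(-R,R)}e(u)+Ce^{-cR}.$$
Subtract $d\sigma|D_r|=r\sigma|\partial D_r|$ from both sides. We have $\int_{-R}^R\partial_t[\phi(u)]\,dt=\sigma+O(e^{-cR})$, and (1.1) bounds the integral of $|\nabla_yu|^2$ by $2\Phi(r)$. Hence
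$$r\Phi'(r)\ge(d-2)\Phi(r)-Ce^{-cR}.$$
Integrating this inequality gives
$$r^{2-d}\mathcal E(B_r,\nu_i)\le R^{2-d}\Phi(R)+CRe^{-cR}\le R^2E+CRe^{-cR}\to0.$$

In all dimensions, a subsequential limit $\nu_\infty$ of the $\nu_i$ therefore satisfies $\mathcal E(B_r,\nu_\infty)=0$ for every $r$. By (1.1), $u=\gamma(x\cdot\nu_\infty)$, where
$$\tfrac12|\gamma'|^2+W(\gamma)=(\phi\circ\gamma)'.$$
So $\gamma$ has finite energy and has limits $p_\pm\in A$ with $\phi(p_-)\le\phi(p_+)$. Asymptotic flatness forces $p_\pm=a_\pm$ and $\nu_\infty=\nu$. The energy of $\gamma$ is then $\sigma$, so $\gamma$ is a connection. ∎

**Proof of Theorem 1.** Fix $\kappa>0$. There is $E_*>0$ such that every flat triple with
$$\kappa R^{-\alpha}\le E\le E_*$$
has a successor. Otherwise there would be a sequence of counterexamples with $E\to0$. If $n=2$, it falls under case (B) of Proposition 7. If $n\ge3$, a subsequence falls under (B) or (C). Either way we have a contradiction.

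Start from a triple in (5.1) with $k$ large, and take successors until $R^\alpha E<\kappa$. This happens after finitely many steps, since $R^\alpha E$ decreases geometrically. Since $E\le E_k$ throughout, the final radius is at least
$$\min\{R_k,\ \theta(\kappa/E_k)^{1/\alpha}\},$$
which tends to infinity with $k$. Thus for each $\kappa>0$ there are flat triples with $R$ arbitrarily large and $R^\alpha E<\kappa$. Lemma 8 finishes the proof. ∎

**Proof of Theorem 3.** (a) By case (A), there are $C_*,E_*>0$ such that every flat triple with $C_*/R\le E\le E_*$ has a successor. Start from (5.1) with $E_k\le E_*/2$, and put $r_j=\theta^jR_k$. Increasing $E$ preserves flatness. So, as long as $r_j\ge2C_*/E_*$, induction gives flat triples
$$\big(r_j,\ \nu_j,\ 4^{-j}E_k+C_*/r_j\big),\qquad|\nu_j-\nu|\le C\big(\sqrt{E_k}+r_j^{-1/2}\big).$$

Given a large $R$, choose $k$ with $R_k\ge R$ and $E_k\le1/R$. Then choose $j$ with $R\le r_j<R/\theta$. This produces a flat triple
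$$(R',\nu',C/R)\qquad\text{with } R\le R'<R/\theta,\quad |\nu'-\nu|\le CR^{-1/2}.$$
The triples $(R',\nu',R^{-1/2})$ are also flat, and they fall under case (A) as $R\to\infty$. The last assertion of Proposition 7, applied to arbitrary sequences, gives $u(R\,\cdot)\to u_\nu$ in $L^1(B_{1/2})$. By scaling, the convergence holds in $L^1_{loc}$.

Write $\nabla[\phi(u)]=q\,\omega$ with $|\omega|=1$ and $0\le q\le e(u)$. The integrand of $\mathcal E(\cdot,\nu)$ equals $e(u)-q+\frac q2|\nu-\omega|^2$. Therefore
$$\mathcal E(B_R,\nu)\le2\,\mathcal E(B_R,\nu')+|\nu-\nu'|^2J(u,B_R)\le CR^{n-2}.$$

(b) Suppose the lower limit is zero. By (a) and Lemma 4(d), there are flat triples $(R_k,\nu,E_k)$ with $R_k\to\infty$ and $R_kE_k\to0$.

Fix $\kappa>0$. By case (C), there is $E_*>0$ such that every flat triple with $\kappa R^{-2}\le E\le E_*/R$ has a successor. Passing to a successor decreases $RE$. So we can iterate as in the proof of Theorem 1 until $R^2E<\kappa$, and the final radius again tends to infinity with $k$. Lemma 8 shows that $u$ is planar. ∎

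**Proof of Corollary 2.** This is the usual blow-down argument [Mo, Ba]. For a set $S$, let $u_S$ equal $a_+$ on $S$ and $a_-$ off $S$.

By Lemma 4(a), the functions $\phi(u(R\,\cdot))$ are bounded in $BV_{loc}$, and $W(u(R\,\cdot))\to0$ in $L^1_{loc}$. So along some sequence $R_k\to\infty$ we have $u(R_k\,\cdot)\to u_S$ in $L^1_{loc}$, with
$$\sigma\operatorname{Per}(S,B_r)\le\liminf R_k^{-d}J(u,B_{rR_k}).$$

Let $T$ have locally finite perimeter, with $T\triangle S\Subset B_r$. Approximate $T\cap B_{2r}$ by smooth sets, and compose $g$ with the signed distance functions of their dilates. This standard construction gives uniformly bounded Lipschitz maps $v_k$ with $v_k(R_k\,\cdot)\to u_T$ in $L^1(B_{2r})$ and
$$\limsup R_k^{-d}J(v_k,B_{(r+\delta)R_k})\le\sigma\operatorname{Per}(T,\overline{B_{r+\delta}})\qquad(0<\delta<r).$$
Apply Lemma 4(b) with $L=\delta R_k$, and then let $\delta\to0$. We get $\operatorname{Per}(S,B_r)\le\operatorname{Per}(T,\overline{B_r})$. Since we may choose $r$ with $\operatorname{Per}(T,\partial B_r)=0$, the set $S$ minimizes perimeter.

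If $u_S$ were constant near $0$, Lemma 4(d) would make $u$ constant. Since $n\le7$, a nontrivial perimeter minimizer in $\mathbb R^n$ is a half-space [Gi, Chapter 17]. Thus $S$ is a half-space with $0\in\partial S$. So $u$ is asymptotically flat, and Theorem 1 applies. ∎

## 6. Remarks on the hypotheses

**Savin's theorem is a special case.** Extend the potential of [S2] by $\frac12W''(\pm1)(s\mp1)^2$ outside $[-1,1]$. By truncation, minimizers subject to $|u|\le1$ are minimizers in our sense. The connection is unique because it solves $g'=\sqrt{2W(g)}$. It is nondegenerate because two decaying solutions of the linearized equation have zero Wronskian.

Suppose $\{u=0\}\cap B_{l_k}$ lies in a slab $\{|x\cdot\xi_k|<o(l_k)\}$, with $l_k\to\infty$. By Lemma 4(a), a subsequence of $u(l_k\,\cdot)$ converges in $L^1$ to a well on each of two half-balls. If the two wells agree, $u$ is constant by Lemma 4(d). Otherwise Theorem 1 applies.

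**A triple-well example.** Take $W(z)=|z^3-1|^2$ on $\mathbb C=\mathbb R^2$. It is analytic, (H2) holds by symmetry, and the connection between any two wells is unique [ABC]. So Theorem 1 applies in every dimension.
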